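\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs,tikz-cd}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theo}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemm}[subsection]{Lemma}
\newtheorem{coro}[subsection]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defi}[subsection]{Definition}

\newcommand{\fX}{\mathfrak X}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\fp}{\mathfrak p}
\newcommand{\sO}{\mathscr O}
\newcommand{\sF}{\mathscr F}
\newcommand{\sM}{\mathscr M}
\newcommand{\sH}{\mathscr H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\bd}{^{\mathrm b}}
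\newcommand{\red}{_{\mathrm{red}}}

\title{Semistable reduction for morphisms of Berkovich spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14G22, 14E15, 12J20}
\keywords{Berkovich spaces, semistable reduction, alterations, flattening}

\begin{document}

\begin{abstract}
Let $k$ be a non-archimedean field of characteristic zero and of any residue characteristic. We prove that every morphism between compact strictly $k$-analytic spaces becomes, after local alterations of its source and target, the generic fibre of a semistable morphism between polystable formal schemes. No smoothness, flatness or algebraicity is assumed. For a proper morphism, one finite covering of the base serves for whole fibres at once. We also show that the statement is false in positive characteristic, already for a flat family of curves over a bidisc.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
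\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

This article gives a normal form for arbitrary morphisms between compact Berkovich spaces in characteristic zero. Ducros showed in \cite{Duc21} how to flatten such a morphism by blow-ups and quasi-étale base changes, and deduced a description of its image. Flatness leaves the singularities of the fibres and of their reductions uncontrolled. We show that if the source may be altered too, then the morphism and a formal model of it can be brought to the simplest monomial form.

\subsection*{The algebraic case}
Let $Y\to X$ be a dominant morphism of algebraic varieties. De Jong's method \cite{dJ96,dJ97} replaces it, after alterations of $X$ and $Y$, by a tower of nodal curves. This leads to morphisms given in étale coordinates by
\[x_i=\prod_{j\in J_i}y_j,\]
where the sets $J_i$ are pairwise disjoint. Abramovich and Karu \cite{AK00} call these morphisms \emph{semistable}.

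The method rests on compactifying the fibres. The fibres of an analytic morphism may have a boundary, and near a point where the morphism is not smooth it need not be algebraic in any coordinates.

\subsection*{Our main theorem}
Let $k$ be a field complete for a non-trivial non-archimedean absolute value. A \emph{chart} is a connected affine formal scheme $\fX$ with an étale morphism to
\[\Spf\ k'^\circ\{x_1,\dots,x_r\}\Big/\Big(\prod_{i\in I_\alpha}x_i-\varpi_\alpha\Big)_\alpha .\]
Here $k'/k$ is finite, the $I_\alpha$ are disjoint and non-empty, and $0\neq\varpi_\alpha\in k'^\circ$. We write $\fX_\eta^*$ for the open subset of the generic fibre on which no $x_i$ vanishes. A morphism of charts $\fY\to\fX$ is \emph{semistable} if the coordinates $y_j$ of $\fY$ make it étale over
\[\fX\{y_1,\dots,y_s\}\Big/\Big(\prod_{j\in J_i}y_j-x_i,\ \ \prod_{j\in J'_\beta}y_j-\varpi'_\beta\Big)_{1\leq i\leq r,\ \beta},\]
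where all the $J_i$ and $J'_\beta$ are disjoint and non-empty, and $0\ne\varpi'_\beta\in k'^\circ$.

\begin{thmA}
Assume $\operatorname{char}k=0$. Let $f\colon Y\to X$ be a morphism between compact strictly $k$-analytic spaces. There are finitely many commutative squares
\[\begin{tikzcd}
\fY_{i,\eta}\ar[r,"h_i"]\ar[d,"f_i"']&Y\ar[d,"f"]\\
\fX_{i,\eta}\ar[r,"g_i"]&X
\end{tikzcd}\]
in which $f_i$ is the generic fibre of a semistable morphism of charts, with the following property. Every point of $Y$ has a preimage $y'$ in some $\fY^*_{i,\eta}$ such that $h_i$ is unramified at $y'$ and $g_i$ is unramified at $f_i(y')$.
\end{thmA}

If $X$ and $Y$ are reduced and $f$ is generically flat, then $Y$ is already covered by the squares in which $g_i$ and $h_i$ are generically quasi-étale. These are the local alterations of the abstract. In general $\fX_{i,\eta}$ may have smaller dimension than $X$. A given coherent sheaf on $Y$ can be put in monomial form at the same time (Theorem \ref{main}).

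Like Ducros's theorem, Theorem A is local on the source. For proper morphisms, algebraic or not, we can cover the base and treat whole fibres (Theorem \ref{proper}).

\begin{thmB}
Assume moreover that $f$ is proper and $X$ is reduced. Then $X$ is covered by finitely many generically quasi-étale morphisms $\fX_{i,\eta}\to X$ with the following property. For each $i$, the reduced closure of $Y\times_X\fX^*_{i,\eta}$ in $Y\times_X\fX_{i,\eta}$ is covered by finitely many generically quasi-étale $\fX_{i,\eta}$-morphisms whose sources are generic fibres of charts semistable over $\fX_i$.
\end{thmB}

De Jong's results hold in every characteristic, and so does Ducros's. Theorem A does not, even if one allows inseparable alterations and asks only for reduced fibres (Theorem \ref{counter}).

\begin{thmC}
If $\operatorname{char}k=p>0$, there is a flat family of affinoid curves over the bidisc which no local alterations of source and target turn into flat families with geometrically reduced fibres.
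\end{thmC}

\subsection*{About our methods}
We work at one generalized point at a time, in the spirit of Zariski's local uniformization and of Hironaka's \emph{étoiles} \cite{Hir73}. Our points take values in valued fields of arbitrary rank on which restricted power series can be evaluated, as in \cite{DvdD88,CL17}. Ultraproducts then provide the finiteness.

The main step is Theorem \ref{alg}. Let $K$ be such a field, algebraically closed, and let $t$ be a new element. A priori, to obtain the algebraically closed field generated by $K$ and $t$ under analytic operations, one must alternate infinitely often between evaluating power series and solving polynomial equations. We show that one round suffices: its valuation ring is the direct limit of completions of \emph{algebraic} relative curves. Temkin's uniformization of one-dimensional valued fields \cite{Tem10} then applies, and we add the variables one by one.

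Approximation modulo powers of a pseudo-uniformizer $\pi$ cannot prove this by itself. Near a degenerate fibre, the discriminants involved are smaller than every power of $\pi$. We treat these infinitesimal quantities with the valuation obtained by inverting $\pi$. Its residue field contains $k$, so it has no wild ramification when $\operatorname{char}k=0$. This explains why the dichotomy depends on the characteristic of $k$ and not on its residue characteristic.

\subsection*{Some applications}
In Section \ref{s-appl} we record that analytic morphisms are algebraic after local alterations, and that they can be flattened with reduced fibres. We also uniformize the image of a morphism by charts, and show that all its fibres have polystable coverings belonging to finitely many families.

\subsection*{Links with earlier work}
\begin{itemize}
\item[$\diamond$] For a quasi-smooth space over a point, quasi-étale coverings with semistable or polystable models are due to Hartl \cite{Har03} and Temkin \cite{Tem17}; see also Berkovich \cite{Ber99} and Zavyalov \cite{Zav}. These proofs use the fact that quasi-smooth spaces are locally algebraic. The reduced fibre theorem \cite{BLR95} is relative, but assumes that $f$ is flat with geometrically reduced fibres.

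\item[$\diamond$] For schemes of characteristic zero, a modification of the source suffices, by Abramovich--Karu \cite{AK00} and Adiprasito--Liu--Temkin \cite{ALT}; see \cite{ALPT} over valuation rings. Abramovich, Temkin and W{\l}odarczyk \cite{ATW} give a relatively functorial algorithm. They observe that it makes sense for analytic spaces, where the existence of the required modification of the base is a separate problem. It does not apply to formal models in mixed characteristic.

\item[$\diamond$] In complex analytic geometry, local monomialization by blow-ups is due to Cutkosky \cite{Cut17}; see also \cite{BB}. Cutkosky's counterexamples in characteristic $p$ \cite{Cut15} concern birational monomialization of algebraic morphisms. Alterations remove that obstruction, but not the one in Theorem C.

\item[$\diamond$] Gabber and Zavyalov \cite{GZ} algebraize an affinoid space in one direction, which they are free to choose. Here the directions are imposed by $f$. Ferreira-Filoramo \cite{FF} removes the quasi-étale morphisms from local flattening in the boundaryless case.
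\end{itemize}

\section{Reminders, conventions, notation}

\subsection{The general framework}
We fix a field $k$ complete for a non-trivial non-archimedean absolute value, and $\pi\in k$ with $0<|\pi|<1$. \emph{Except in Section \ref{s-charp}, $k$ has characteristic zero.} Analytic spaces are those of \cite{Ber93}; they and all affinoid algebras are strict. A hat denotes $\pi$-adic completion.

\subsection{Affinoid algebras}\label{aff}
We use the following facts from \cite[Chapter 6]{BGR}. Homomorphisms between affinoid algebras are continuous, and ideals are closed. If $A$ is a quotient of $k\{T\}$, its ring $A^\circ$ of power-bounded elements is integral over $k^\circ\{T\}$. If $A$ is reduced, $A^\circ$ is bounded. If $S$ is a flat $k^\circ$-algebra, topologically of finite type, with reduced special fibre, then $S=S[1/\pi]^\circ$ and the spectral norm takes its values in $|k|$.

Affinoid algebras are excellent. For every ideal $I$ of $A[T]$, the homomorphism $A[T]/I\to A\{T\}/IA\{T\}$ is regular \cite[Thm.~3.3]{Duc09}. In particular it is flat and preserves normality.

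\subsection{Unramified morphisms and generic points}\label{generic}
A morphism $Y'\to Y$ is \emph{unramified} at $y'$ if $\Omega^1_{Y'/Y}$ vanishes at $y'$; a boundary is allowed. It is quasi-étale at $y'$ if it is also flat there. Both conditions are Zariski-open, and ``generically'' means on a dense Zariski-open subset.

Let $d_k(y)$ be the residual transcendence degree of $\sH(y)/k$ plus the rational rank of $|\sH(y)^\times|/|k^\times|$. The set $\mathsf A(Y)$ of points with $d_k(y)=\dim_yY$ is dense in $Y$, and lies in every dense Zariski-open subset. We need two facts.
\begin{enumerate}
\item If $Y$ is reduced, every morphism to $Y$ is flat at all points above $\mathsf A(Y)$ \cite[Thm.~10.3.7]{Duc18}.
\item If $X$ is reduced and $Y\to X$ is flat at $y\in\mathsf A(Y)$, the image of $y$ lies in $\mathsf A(X)$ \cite[Lemme 7.1]{Duc21}.
\end{enumerate}

\subsection{Valued fields}\label{val}
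Valuations have arbitrary rank, and $K^\circ$ is the valuation ring of $K$. We use the following results.
\begin{enumerate}
\item Let $\Lambda$ be an integrally closed local domain. If $z\in\Frac(\Lambda)^\times$ is a root of a polynomial over $\Lambda$ having a unit coefficient, then $z\in\Lambda$ or $z^{-1}\in\Lambda$ \cite[Thm.~67]{Kap}.
\item (Ostrowski) A henselian valued field is algebraically closed if its value group is divisible and its residue field is algebraically closed of characteristic zero.
\item Let $F/K$ be a finitely generated extension of valued fields of transcendence degree one, with $K$ algebraically closed. There is $x\in F\setminus K$ such that $F^\circ$ is a localization of an étale $K(x)^\circ$-algebra \cite[Thm.~2.1.8]{Tem10}. See also Kuhlmann \cite{Kuh}.
\end{enumerate}

\section{Fields with analytic structure}

\begin{defi}
An \emph{an-field} is a valued field $K\supset k$, with $K^\circ\cap k=k^\circ$, equipped for all $n$ and all $x\in(K^\circ)^n$ with a $k^\circ$-algebra homomorphism
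\[k^\circ\{T_1,\dots,T_n\}\to K^\circ,\qquad\varphi\mapsto\varphi(x).\]
These homomorphisms must send $T_i$ to $x_i$ and be compatible with composition of power series.

A \emph{morphism} $\sigma\colon K\to L$ of an-fields is a $k$-homomorphism with $\sigma(K^\circ)\subset L^\circ$ that commutes with these evaluations. It need not be local. An \emph{an-subfield} always carries the induced valuation.
\end{defi}

We put $K\bd=K^\circ[1/\pi]$. This is a valuation ring containing $k$, with maximal ideal $\bigcap_N\pi^NK^\circ$.

\subsection{Points}\label{points}
Let $A=k\{T\}/J$ be an affinoid algebra. A \emph{$K$-point} of $A$, or of $\sM(A)$, is a homomorphism $\xi\colon A\to K$ induced by evaluation at some $x\in(K^\circ)^n$.

Such a $\xi$ maps $A^\circ$ into $K^\circ$, and $\xi(\varphi(a))=\varphi(\xi(a))$ for all $a\in(A^\circ)^m$ and $\varphi\in k^\circ\{S_1,\dots,S_m\}$. Indeed, each $a_i$ is a root of a monic polynomial in $k^\circ\{T\}[S_i]$, and dividing by these polynomials reduces us to $\varphi\in k^\circ\{T\}[S]$. So the notion does not depend on the presentation, and is functorial in $A$. A point is determined by its values on the $T_i$, and the formation of $K$-points commutes with fibre products.

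We call $\sM(B)\to\sM(A)$ \emph{unramified} at a point $B\to K$ if $\Omega^1_{B/A}\otimes_BK=0$. Equivalently, some element annihilating $\Omega^1_{B/A}$ has non-zero value in $K$.

\subsection{Affinoid subalgebras and closure}
An \emph{affinoid subalgebra} of $K$ is the image $A$ of a $K$-point. These form a directed set, with $\bigcup A=K\bd$ and $\bigcup A^\circ=K^\circ$.

Suppose $K$ is algebraically closed. For $E\subset K$, let $\cl(E)$ be the smallest algebraically closed an-subfield containing $E$. The division argument of \ref{points} shows that $\cl(\emptyset)$ is the algebraic closure $k^a$ of $k$.

An extension $K\subset L$ of algebraically closed an-fields is \emph{simple} if $L=\cl(K,t)$ for some $t\notin K$. A \emph{chain of length $n$} is a sequence $k^a=K_0\subset\dots\subset K_n$ of simple extensions. If $L=\cl(\zeta(B))$ for a point $\zeta\colon B\to L$, we obtain a chain ending at $L$ by adjoining the values of affinoid generators of $B$ and omitting the redundant ones.

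\subsection{Ultraproducts}\label{ultra}
Complete extensions of $k$ are an-fields. So is any ultraproduct $\Omega$ of a family $(H_\lambda)$ of them, and $\Omega$ is algebraically closed if the $H_\lambda$ are. A family of $H_\lambda$-points of an affinoid space defines an $\Omega$-point.

Affinoid algebras have finitely many generators and relations. Hence every $\Omega$-point comes from a family of $H_\lambda$-points defined for almost all $\lambda$, and two such families agree almost everywhere. If a function is non-zero, or a morphism is unramified, at the $\Omega$-point, then the same holds at almost all members of the family.

\section{Algebraization in relative dimension one}

We start with a version of Noether normalization. The cohomological step in its proof is the classical argument of Zariski and Fujita on finite base loci.

\begin{lemm}\label{noether}
Let $F/K$ be an extension of valued fields of transcendence degree one, with $K$ algebraically closed. Let $x_1,\dots,x_n\in F^\circ$. There is $s\in F^\circ$ such that all the $x_i$ are integral over $K^\circ[s]$.
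\end{lemm}

\begin{proof}
We may assume that some $x_i$ is not in $K$. Let $C\subset\mathbf P^n_{K^\circ}$ be the closure of $U=\Spec K^\circ[x]$. It is integral, flat and of finite presentation over $K^\circ$ \cite[I, 3.4.7]{RG71}, and its fibres have pure dimension one. Let $c$ be a closed point of the special fibre of $U$ in the closure of the centre of $F^\circ$. Then $\sO_{C,c}\subset F^\circ$.

Choose $h\in K^\circ[x]$ vanishing at $c$ and at no generic point of the special fibre of $U$. Then $\mathrm V(h)$ is quasi-finite at $c$ over the henselian ring $K^\circ$. So it has an open and closed subscheme $D$ which is finite over $K^\circ$ and contains $c$. Being proper, $D$ is closed in $C$. It is an effective Cartier divisor on $C$, disjoint from $Z=C\setminus U$.

We claim that for some $m\geq1$ a global section of $\sO(mD)$ generates this sheaf at $c$. The pair formed by $\sO(D)$ and its canonical section descends to a projective scheme $C_0$ over a noetherian subring of $K^\circ$, in such a way that the zero scheme $D_0$ is finite. After replacing $C_0$ by the schematic image of $C$, it is integral and $D_0$ is a Cartier divisor. As $D_0$ is affine, we have exact sequences
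\[H^0(\sO(mD_0))\to H^0(\sO(mD_0)|_{D_0})\to H^1(\sO((m-1)D_0))\to H^1(\sO(mD_0))\to0.\]
A sequence of surjections between noetherian modules is eventually a sequence of isomorphisms. So the first arrow is onto for large $m$, and the claim follows by pulling back to $C$.

We thus have a rational function $w$, regular on $C\setminus D$, with $1/w$ in the maximal ideal of $\sO_{C,c}$. Since $Z$ is proper, there is a monic non-constant $Q\in K^\circ[T]$ such that $Q(w)$ vanishes on $Z$. Put $s=1/Q(w)$; then $s\in\sO_{C,c}\subset F^\circ$. A valuation ring of $K(x)$ containing $K^\circ[s]$ cannot have its centre on $Z$, so it contains the $x_i$. Hence the $x_i$ are integral over $K^\circ[s]$.
\end{proof}

\subsection{The construction}\label{constr}
Let $K$ be an algebraically closed an-field. Let $F$ be an algebraically closed valued extension of $K$ of transcendence degree one; no analytic structure is given on $F$. Consider the subrings $R=A^\circ[x]$ of $F^\circ$, where $A$ is an affinoid subalgebra of $K$ and $x$ is a finite tuple in $F^\circ$. They form a directed set with union $F^\circ$. Put
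\[\cO=\varinjlim_R\widehat R,\qquad\cB=\cO[1/\pi].\]
These rings have no $\pi$-torsion. If $A[x]=A[T]/I$, then $\widehat R[1/\pi]=A\{T\}/IA\{T\}$. This affinoid algebra is non-zero, because $\pi$ is not a unit of $R$, and it is flat over the domain $A[x]$. Hence $R\to\widehat R$ is injective, and $F^\circ\subset\cO$. Restricted power series can be evaluated in each $\widehat R$, and therefore in $\cO$.

\begin{theo}\label{alg}
With this notation:
\begin{enumerate}
\item Every element of $\cO$ is an element of $F^\circ$ times a unit. The ring $\cO$ is a valuation ring dominating $F^\circ$, so $L=\Frac\cO$ is an an-field extending $K$.
\item The field $L$ is algebraically closed.
\item Let $\sigma\colon K\to\Omega$ be a morphism of an-fields. Every extension of $\sigma$ to a field embedding $F\to\Omega$ mapping $F^\circ$ into $\Omega^\circ$ extends to a morphism $L\to\Omega$.
\end{enumerate}
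\end{theo}

\begin{proof}
We proceed in several steps.

\subsubsection{Reduction modulo powers of $\pi$}\label{st1}
We have $\cO/\pi^N=F^\circ/\pi^N$ for all $N$. The pair $(\cO,\pi\cO)$ is henselian, being a direct limit of henselian pairs. As $F^\circ$ is henselian, $\cO$ is a henselian local ring dominating $F^\circ$.

Put $\fp=\bigcap_N\pi^N\cO$, and let $g\in\cO\setminus\pi^N\cO$. Write $g=g_0+\pi^{N+1}g_1$ with $g_0\in F^\circ$ and $g_1\in\cO$. Then $g_0\notin\pi^NF^\circ$, so $g_0$ divides $\pi^N$, and $g\in g_0(1+\pi\cO)$. It follows that $\cB$ is local with maximal ideal $\fp$, and that
\[\cB^\times=F^\circ[1/\pi]^\times\cdot\cO^\times .\]

\subsubsection{The ring $\cB$ is an integrally closed domain}
By excellence, the normalization of $A[x]$ has the form $A[x,y]$ for a finite tuple $y$ in $F$. After multiplication by a power of $\pi$, the $y_j$ are integral over $A^\circ[x]$, and so lie in $F^\circ$. By \ref{aff}, the rings $R$ for which $\widehat R[1/\pi]$ is normal are therefore cofinal. So $\cB$ is a normal local ring.

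\subsubsection{Power series in one variable}\label{st3}
Let $s\in F^\circ$ and $0\neq\varphi=\sum a_iS^i\in A\{S\}$. We show that $\varphi(s)\in F\cdot\cB^\times$. We may enlarge $A$ at will.

By noetherianity and the open mapping theorem, there is $r$ such that $a_i=\sum_{j\leq r}c_{ij}a_j$ for all $i$, with $c_{ij}\in A^\circ$ tending to $0$ as $i\to\infty$. Let $a$ be one of $a_0,\dots,a_r$ of largest absolute value in $K$. Enlarge $A$ so that $a_j/a\in A^\circ$ for $j\le r$. Dividing by $a$, we may assume that $\varphi\in A^\circ\{S\}$ has a coefficient equal to $1$.

If $\varphi(s)\notin\fp$ we are done, so assume $\varphi(s)\in\fp$. Let $d$ be the degree of the reduction of $\varphi$ modulo the maximal ideal of $K^\circ$. Choose $P\in A^\circ[S]$ congruent to $\varphi$ modulo $\pi^{d+1}$. It has exactly $d$ roots $\lambda_1,\dots,\lambda_d$ in $K^\circ$, and
\[\prod_j|s-\lambda_j|=|P(s)|\leq|\pi|^{d+1}.\]
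So $|s-\lambda|\leq|\pi|$ for some $\lambda\in K^\circ$, which we may assume to lie in $A^\circ$. Write $\varphi(\lambda+S)=\sum c_iS^i$. Some $c_i$ has absolute value $1$.

For $c\in K^\circ$ put $\nu(c)=\sup\{q\in\mathbf Q:|c|\leq|\pi|^q\}\in[0,\infty]$. Choose a rational number $q\in[1/2,1]$ such that $\nu(c_i)+qi$ attains its minimum at a single index $m$; this excludes only finitely many $q$. The other values exceed the minimum by more than some rational $\varepsilon>0$. Take $\rho,\varpi\in k^a$ with $|\rho|=|\pi|^q$ and $|\varpi|=|\pi|^\varepsilon$.

Since $\nu(c_m)<\infty$, we may assume that $A$ contains $\rho$, $\varpi$ and $c_m^{-1}$. For $i\neq m$ the elements $e_i=c_i\rho^i/(\varpi c_m\rho^m)$ lie in $K^\circ$, and they tend to $0$ in $A$. After one more enlargement they all lie in $A^\circ$. Now
\[\varphi(\lambda+\rho S)=c_m\rho^m\Big(S^m+\varpi\sum_{i\neq m}e_iS^i\Big).\]
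By Weierstrass preparation over the $\varpi$-adically complete ring $A^\circ$, the last factor is a polynomial times a unit of $A^\circ\{S\}$. Evaluating at $(s-\lambda)/\rho\in F^\circ$ gives the claim.

\subsubsection{Proof of \textnormal{(1)}}
Let $0\neq g\in\cB$, coming from $\widehat R[1/\pi]$. By Lemma \ref{noether} we may assume that $R$ is finite over $A^\circ[s]$ for some $s\in R$. Then $\widehat R$ is finite over $A^\circ\{S\}$. By \ref{st3}, $g$ therefore satisfies an equation
\[\sum_{i\in I}b_i\epsilon_ig^i=0,\qquad I\neq\emptyset\text{ finite},\quad b_i\in F^\times,\quad\epsilon_i\in\cB^\times .\]

Suppose that $g\notin F^\times\cB^\times$, and let $c\in F^\times$. Divide the equation by one of the $b_ic^i$ of largest absolute value. This shows that $g/c$ is a root of a polynomial over $\cB$ with a unit coefficient. By \ref{val}(1), $g/c$ or $c/g$ lies in $\cB$, and hence in $\fp$.

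For $i<j$ in $I$, the ratio of the $j$-th term of the equation to the $i$-th is a unit times $(g/c)^{j-i}$, where $c^{j-i}=b_i/b_j$. So this ratio or its inverse lies in $\fp$. There is then one term $\tau$ such that all the others lie in $\fp\tau$, and the sum cannot vanish. This contradiction shows that $g\in F^\times\cB^\times$.

By \ref{st1}, $g\in F^\times\cO^\times$. We have $F\cap\cO=F^\circ$ because $\cO$ dominates $F^\circ$, and (1) follows.

\subsubsection{Proof of \textnormal{(2)}}
The valuation ring $\cB$ is henselian, since it is a localization of the henselian valuation ring $\cO$. Its value group is divisible by (1). Its residue field $\ell=\cB/\fp$ contains $k$, so has characteristic zero. By \ref{val}(2), it suffices to show that $\ell$ is algebraically closed.

The ring $\ell^\circ=\cO/\fp$ is a henselian valuation ring, and $\ell=\ell^\circ[1/\pi]$. Let $P\in\ell^\circ[T]$ be monic and irreducible. It is separable, so $\pi^N\in(P,P')$ for some $N$. There is a monic polynomial over $F^\circ$ congruent to $P$ modulo $\pi^{2N+1}$; let $z\in\ell^\circ$ be the image of one of its roots. Then $|P(z)|\leq|\pi|^{2N+1}$, and hence $|P'(z)|\geq|\pi|^N$. By Hensel's lemma $P$ has a root in $\ell$.

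\subsubsection{Proof of \textnormal{(3)}}
Let $\tau\colon F\to\Omega$ be the given embedding. The $\Omega$-point of $A\{T\}$ defined by $\sigma|_A$ and $T\mapsto\tau(x)$ kills $I$. It thus gives a homomorphism $\widehat R\to\Omega^\circ$ extending $\tau|_R$. These homomorphisms are compatible, because points are determined by their values on generators. The resulting map $\cO\to\Omega^\circ$ is injective by (1), so it extends to $L$.
\end{proof}

\begin{coro}\label{simple}
Let $L=\cl(K,t)$ be a simple extension of $K$, and let $F$ be the algebraic closure of $K(t)$ in $L$. Then $L^\circ=\varinjlim\widehat R$.
\end{coro}

\begin{proof}
By (3), the field constructed from $F$ maps to $L$, and by (1) its valuation is the induced one. By (2), its image is an algebraically closed an-subfield containing $K$ and $t$.
\end{proof}

\begin{coro}\label{goingup}
Let $\sigma\colon K\to\Omega$ be a morphism of algebraically closed an-fields, and let $\theta\in\Omega$. There is a trivial or simple extension $L=\cl(K,t)$ of $K$, and an extension of $\sigma$ to a morphism $L\to\Omega$ with $\sigma(t)=\theta$.
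\end{coro}

\begin{proof}
View $K$ as a subfield of $\Omega$, keeping its own valuation. We may assume $\theta\notin K$. Let $F$ be the algebraic closure of $K(\theta)$ in $\Omega$, and put $V=F\cap\Omega^\circ$. Then $V\cap K$ is the localization of $K^\circ$ at a prime $\mathfrak q$. Extend the valuation ring $K^\circ/\mathfrak q$ to the residue field of $V$, and let $F^\circ\subset V$ be the preimage of this extension. We have $F^\circ\cap K=K^\circ$, and Theorem \ref{alg} applies.
\end{proof}

\begin{coro}\label{unram}
Let $B\to B'$ be a homomorphism of affinoid algebras, with $\sM(B')$ quasi-smooth of pure dimension $n$. Let $\zeta\colon B'\to L$ be a point. Assume that $L=\cl(\zeta(B))$ and that $L$ is the last term of a chain of length $n$. Then $\sM(B')\to\sM(B)$ is unramified at $\zeta$.
\end{coro}

\begin{proof}
Let $K_0\subset\dots\subset K_n=L$ be the chain. Let $\mathcal D_j$ be the $L$-vector space of $k$-derivations $\partial\colon K_j\to L$ satisfying the chain rule for all restricted power series.

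Write $K_j=\cl(K_{j-1},t)$ and use Corollary \ref{simple}. Any $\partial\in\mathcal D_{j-1}$ extends to a derivation of $F$, with an arbitrary value at $t$. Its values on $A$ and on $x$ define, by the chain rule, a derivation of $A\{T\}$ which kills $I$. We obtain compatible derivations of the rings $\widehat R$, and hence an element of $\mathcal D_j$. So $\mathcal D_j\to\mathcal D_{j-1}$ is onto with non-zero kernel, and $\dim\mathcal D_n\geq n$.

The kernel of an element of $\mathcal D_n$ is an algebraically closed an-subfield of $L$. The composite
\[\mathcal D_n\to\operatorname{Hom}_{B'}(\Omega^1_{B'/k},L)\to\operatorname{Hom}_B(\Omega^1_{B/k},L)\]
is therefore injective. The middle space has dimension $n$, so the first arrow is bijective and the second is injective. This means that $\Omega^1_{B'/B}\otimes L=0$.
\end{proof}

\section{Charts and towers}

\subsection{Monomials}
Charts and semistable morphisms were defined in the introduction. A chart $\fX$ has reduced special fibre, so $\sO(\fX)=\sO(\fX_\eta)^\circ$. Its generic fibre is quasi-smooth and connected, hence irreducible.

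An \emph{atom} of $\fX$ is a coordinate or a non-zero element of $k'^\circ$. A \emph{monomial} is a product of atoms. A $k^\circ$-morphism of charts is \emph{monomial} if it pulls back every atom to a monomial times a unit. It suffices to check this on coordinates: for constants it follows from the statement on the spectral norm in \ref{aff}.

A coherent sheaf on $\fX_\eta$ is \emph{monomial} if it is a direct sum of copies of $\sO$ and of sheaves $\sO/(\mu)$ with $\mu$ a monomial. This property is preserved by monomial morphisms.

\subsection{Towers}
A morphism $\fY\to\fX$ to a chart is \emph{elementary} if $\fY$ is connected, affine and étale over $\fX\{u\}$, or over $\fX\{u,v\}/(uv-w)$ for an atom $w$. Then $\fY$ is a chart. Its coordinates are those of $\fX$ and the new variables, with $w$ removed if it is a coordinate.

A \emph{tower} is a composition of elementary morphisms, possibly of length zero. By induction on the length, a tower is semistable.

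The next lemma is a local form of the usual resolution of nodes, as in \cite{dJ96}.

\begin{lemm}\label{nodes}
Let $\fX$ be a chart and let $\mu$ be a monomial times a unit. Let $\fY$ be affine and étale over $\fX\{u,v\}/(uv-\mu)$. There are finitely many elementary morphisms $\fY_l\to\fX$, with $\fX$-morphisms $\fY_l\to\fY$, such that:
\begin{enumerate}
\item $u$ and $v$ are monomials times units on $\fY_l$;
\item $\fY^*_{l,\eta}\to\fY_\eta$ is unramified;
\item for every an-field $K$, every $K$-point of $\fY_\eta$ above $\fX^*_\eta$ lifts to some $\fY^*_{l,\eta}$.
\end{enumerate}
\end{lemm}

\begin{proof}
Write $\mu=\epsilon w_1\cdots w_N$ with $\epsilon$ a unit, $N\geq1$, and the $w_l$ atoms, not necessarily distinct. Map $\fX\{u',v'\}/(u'v'-w_l)$ to $\fX\{u,v\}/(uv-\mu)$ by
\[u=w_1\cdots w_{l-1}\,u',\qquad v=\epsilon\,w_{l+1}\cdots w_N\,v'.\]
Take the connected components of the pull-backs of $\fY$. Properties (1) and (2) are clear. For (3), choose $l$ with $|w_1\cdots w_l|\leq|u|\leq|w_1\cdots w_{l-1}|$ at the given point.
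\end{proof}

\begin{coro}\label{basechange}
Let $\fY\to\fX$ be a tower and let $\fX'\to\fX$ be a monomial morphism of charts. There are finitely many towers $\fY_l\to\fX'$, with monomial $\fX$-morphisms $\fY_l\to\fY$, such that the morphisms
\[\fY^*_{l,\eta}\to\fY_\eta^*\times_{\fX_\eta}\fX'^*_\eta\]
are unramified, and jointly surjective on $K$-points for every an-field $K$.
\end{coro}

\begin{proof}
Pull back the elementary steps one at a time, applying Lemma \ref{nodes} at each node and passing to connected components.
\end{proof}

\begin{lemm}\label{curves}
Let $F/K$ be an extension of valued fields of transcendence degree one, with $K$ algebraically closed. Let $E\subset F^\circ\setminus\{0\}$ be finite. There is a subring $R\subset F^\circ$, étale over $K^\circ[u]$ or over $K^\circ[u,v]/(uv-a)$ with $a\neq0$, in which every $e\in E$ is a unit times $cu^iv^j$. Here $c\in K^\circ$, $i,j\geq0$, and $j=0$ in the first case.
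\end{lemm}

\begin{proof}
Suppose first that $F=K(x)$. Let $\Sigma\subset K$ be a non-empty finite set containing the zeros and poles in $K$ of the elements of $E$. After a translation, $0\in\Sigma$ and $|x|\leq|x-\lambda|$ for all $\lambda\in\Sigma$. For $\lambda\neq0$, write $x-\lambda$ as $-\lambda(1-x/\lambda)$ if $|x|\leq|\lambda|$, and as $x(1-\lambda/x)$ otherwise. The factors in parentheses have absolute value $1$.

Each $e\in E$ is a product of such factors, of their inverses, and of some $cx^n\in F^\circ$. The latter is in $K^\circ$, or is a power of an element of $F^\circ$ of the form $x/\lambda$ or $\lambda/x$ with $\lambda\in K^\times$. Among the finitely many elements $x/\lambda$ met so far, let $u$ have the largest absolute value. Choose $v$ in the same way among the $\lambda/x$. Then $0\neq uv\in K^\circ$, and we take for $R$ the ring $K^\circ[u,v]$ with the above factors inverted. If one of the two lists is empty we omit its variable; if both are, we use $x$ or $1/x$.

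In general we may assume $F/K$ finitely generated. By \ref{val}(3), $F^\circ$ is a localization of an étale $K(x)^\circ$-algebra $Q$. Since $Q$ is a finite product of domains, we may assume $Q\subset F^\circ$. The fields $F$ and $K(x)$ have the same value group. So, after localizing $Q$, each $e\in E$ can be written $e_0\epsilon$ with $e_0\in K(x)^\circ$ and $\epsilon\in Q^\times$.

By the first case, $K(x)^\circ$ is a directed union of rings $R_0$ which satisfy the lemma for the $e_0$. For $R_0$ large, $Q=R\otimes_{R_0}K(x)^\circ$ with $R$ étale over $R_0$. By flatness $R\subset Q$, and for $R_0$ large $R$ contains all the $\epsilon^{\pm1}$.
\end{proof}

\begin{prop}\label{towers}
Let $K_0\subset\dots\subset K_n$ be a chain. Let $A_0\to\dots\to A_n$ be homomorphisms of affinoid algebras, with compatible points $\xi_j\colon A_j\to K_j$. Let $E_j\subset A_j$ be finite sets with $\xi_j(E_j)\subset K_j^\circ\setminus\{0\}$. There are elementary morphisms
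\[\fX_n\to\dots\to\fX_0=\Spf k'^\circ,\]
compatible morphisms $\fX_{j,\eta}\to\sM(A_j)$, and compatible lifts of the $\xi_j$ to $K_j$-points of $\fX^*_{j,\eta}$, such that every element of $E_j$ is a monomial times a unit of $\sO(\fX_j)$.
\end{prop}

\begin{proof}
We argue by induction on $n$. If $n=0$, take for $k'$ the image of $\xi_0$.

Let $n>0$, and write $K_n^\circ=\varinjlim\widehat R$ as in Corollary \ref{simple}, with $R=A^\circ[x]$ and $A\subset K_{n-1}$. The algebras $A_n$ and $A_{n-1}$ have finitely many generators and relations. So for $R$ large, $A$ contains $\xi_{n-1}(A_{n-1})$ and $\xi_n$ factors through an $A_{n-1}$-homomorphism $A_n\to\widehat R[1/\pi]$. By Theorem \ref{alg}(1) we may also assume that each $e\in E_n$ maps to an element $e'\in R$ times a unit of $\widehat R$.

Apply Lemma \ref{curves} to the $e'$ and the non-zero $x_i$. After enlarging $A$, the resulting étale algebra and the finitely many identities in it descend to $A^\circ$. The descended algebra is flat over $A^\circ$, so it is still a subring of $F^\circ$. We may thus assume that $R$ is étale over $A^\circ[u]$ or over $A^\circ[u,v]/(uv-a)$, and that each $e\in E_n$ is a unit times $c_eu^iv^j$ in $\widehat R$, with $a,c_e\in A^\circ\setminus\{0\}$.

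Apply the induction hypothesis with $A$ in place of $A_{n-1}$, and with the finite subset of $A$ formed by $\xi_{n-1}(E_{n-1})$, the $c_e$, and $a$ if it occurs. We get $\fX_{n-1}\to\dots\to\fX_0$ and a homomorphism $A^\circ\to\sO(\fX_{n-1})$. Put
\[\fY=\Spf\widehat R\times_{\Spf A^\circ}\fX_{n-1}.\]
Its generic fibre maps to $\sM(A_n)$ and carries a $K_n$-point lifting $\xi_n$.

If $R$ is étale over $A^\circ[u]$, let $\fX_n$ be the connected component of $\fY$ carrying this point. Otherwise $a$ is a monomial times a unit on $\fX_{n-1}$, and we let $\fX_n$ be one of the charts of Lemma \ref{nodes} to which the point lifts.
\end{proof}

\section{Semistable reduction of a morphism}

\begin{defi}
Let $Z$ be a compact analytic space and let $W\subset Z$. A finite family of morphisms $h_i\colon\fY_{i,\eta}\to Z$, where the $\fY_i$ are charts, \emph{uniformizes} $W$ if every point of $W$ has a preimage in some $\fY^*_{i,\eta}$ at which $h_i$ is unramified.
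\end{defi}

\begin{lemm}\label{dense}
Suppose that $(h_i)$ uniformizes a Zariski-open subset $W$ of $Z$. Then the images of those $h_i$ which are generically quasi-étale as morphisms to $Z\red$ cover the closure of $W$.
\end{lemm}

\begin{proof}
Each $h_i$ factors through $Z\red$. If it is unramified at a point above $\mathsf A(Z)$, it is quasi-étale over $Z\red$ there by \ref{generic}(1). Since its source is irreducible, it is then generically quasi-étale. The union of the images of these $h_i$ is compact and contains $\mathsf A(Z)\cap W$, which is dense in $W$.
\end{proof}

\begin{defi}
Let $f\colon Y\to X$ be a morphism and let $\sF$ be a coherent sheaf on $Y$. A \emph{semistable square} consists of a semistable morphism of charts $\fY\to\fX$ and of morphisms $h\colon\fY_\eta\to Y$ and $g\colon\fX_\eta\to X$ compatible with $f$, such that $h^*\sF$ is monomial. A point of $\fY_\eta$, ordinary or with values in an an-field, is \emph{admissible} if it lies in $\fY_\eta^*$, if $h$ is unramified at it, and if $g$ is unramified at its image.
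\end{defi}

Here is our main theorem, of which Theorem A is the case $\sF=0$.

\begin{theo}\label{main}
Let $f\colon Y\to X$ be a morphism between compact analytic spaces and let $\sF$ be a coherent sheaf on $Y$. There is a finite family of semistable squares $(\fY_i\to\fX_i,h_i,g_i)$ with the following properties.
\begin{enumerate}
\item Every point of $Y$ is the image of an admissible point.
\item The images of those $h_i$ which are generically quasi-étale over $Y\red$ cover $Y$.
\item If $X$ is reduced and the flat locus of $f$ is dense, then \textnormal{(2)} remains true when we also require $g_i$ to be generically quasi-étale.
\end{enumerate}
\end{theo}

\subsection{Comments}
Taking $\sF=\sO_Z$ for a closed subspace $Z$ of $Y$, we find that each $h_i^{-1}(Z)$ is either everything or the divisor of a monomial.

We do not control the degrees of the $g_i$ and $h_i$, nor their ramification loci, and we do not factor them into blow-ups. In particular the theorem does not replace that of \cite{Duc21}, which holds in all characteristics and for non-strict spaces, and does not alter the source. Nor does it recover the fact that the coverings of \cite{Har03,Tem17} are quasi-étale everywhere.

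\subsection{Proof of Theorem \ref{main}}

\subsubsection{The statement at one point}\label{onepoint}
Suppose that $X=\sM(A)$ and $Y=\sM(B)$. Let $\zeta\colon B\to L$ be a point with $L=\cl(\zeta(B))$, and put $K=\cl(\zeta(A))$. We claim that there is a semistable square, with $\fY\to\fX$ a tower, and an admissible $L$-point of $\fY_\eta$ lifting $\zeta$ whose image in $\fX_\eta$ is a $K$-point.

Choose a chain $K_0\subset\dots\subset K_n=L$ with $K_m=K$, by adjoining first generators of $A$ and then generators of $B$. Choose a presentation matrix of $\sF(Y)$ with entries in $B^\circ$. Over the valuation ring $L^\circ$, it can be made diagonal by multiplying it on both sides by invertible matrices. Let $B'\supset\zeta(B)$ be an affinoid subalgebra of $L$ containing the entries of these matrices and of their inverses.

Apply Proposition \ref{towers} with $A_j=k$ for $j<m$, with $A_j=A$ for $m\leq j<n$, and with $A_n=B'$. Take for $E_n$ the set of non-zero diagonal entries, and take the other $E_j$ empty. Put $\fX=\fX_m$ and $\fY=\fX_n$. This is a semistable square. The generic fibres have dimensions $m$ and $n$, so the lifted point is admissible by Corollary \ref{unram}, applied to $K$ and to $L$.

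\subsubsection{Proof of \textnormal{(1)}}\label{compactness}
For each semistable square, consider the image in $Y$ of its set of admissible points. Suppose that no finite number of these images covers $Y$. Then some ultrafilter on the set $Y$ contains none of them.

By compactness, this ultrafilter contains an affinoid domain $\sM(B)$ which maps into an affinoid domain $\sM(A)$ of $X$. Let $\Omega$ be the ultraproduct of the completed algebraic closures of the fields $\sH(y)$. Apply \ref{onepoint} to the tautological point $\zeta\colon B\to\cl(\zeta(B))\subset\Omega$. By \ref{ultra}, almost every $y$ is the image of an admissible point of the square obtained. This is a contradiction.

\subsubsection{Proof of \textnormal{(2)} and \textnormal{(3)}}
Assertion (2) follows from Lemma \ref{dense}. Under the assumptions of (3) we have $f(\mathsf A(Y))\subset\mathsf A(X)$ by \ref{generic}(2). So for a square with an admissible point above $\mathsf A(Y)$, the argument of that lemma applies to $g_i$ as well as to $h_i$.\qed

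\medskip
We turn to proper morphisms. Theorem B follows from the next result, by Lemma \ref{dense} applied to $X$ and to each $Y\times_X\fX_{i,\eta}$.

\begin{theo}\label{proper}
Let $f\colon Y\to X$ be a proper morphism between compact analytic spaces and let $\sF$ be a coherent sheaf on $Y$. There is a finite family $(\fX_{i,\eta}\to X)_i$ which uniformizes $X$, and each member $\fX$ of which has the following property.
\begin{itemize}
\item[$(*)$] There are finitely many semistable morphisms $\fY_j\to\fX$, and $\fX_\eta$-morphisms $\fY_{j,\eta}\to Y\times_X\fX_\eta$, which uniformize $Y\times_X\fX^*_\eta$ and pull $\sF$ back to monomial sheaves.
\end{itemize}
\end{theo}

\begin{proof}
We may assume $X=\sM(A)$. We use Kiehl's form of properness, which is equivalent to Berkovich's \cite{Tem00}. After passing to a finite affinoid covering of $X$, it provides finitely many affinoid domains
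\[W_\alpha=\sM(B_\alpha)\subset Y,\qquad B_\alpha=A\{T_1,\dots,T_N\}/J_\alpha,\]
such that the subsets $V_\alpha=\{|T_1|<1,\dots,|T_N|<1\}$ of the $W_\alpha$ already cover $Y$.

Let $\xi\colon A\to K$ be a point with $K=\cl(\xi(A))$. By the ultrafilter argument of \ref{compactness}, it suffices to find a chart $\fX$ over $X$ satisfying $(*)$, and a lift of $\xi$ to $\fX^*_\eta$ at which $\fX_\eta\to X$ is unramified. Suppose that there is none.

\subsubsection{A directed family of candidates}
Call a \emph{pointed tower} a semistable square in which $\fY\to\fX$ is a tower, together with a lift of $\xi$ to a $K$-point of $\fX_\eta^*$. Consider the triples $\lambda=(A_\lambda,E_\lambda,\mathcal T_\lambda)$ such that:
\begin{itemize}
\item[$\diamond$] $A_\lambda$ is an affinoid subalgebra of $K$ containing $\xi(A)$;
\item[$\diamond$] $E_\lambda$ is a finite subset of $A_\lambda^\circ\setminus\{0\}$;
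\item[$\diamond$] $\mathcal T_\lambda$ is a finite set of pointed towers, for each of which the $K$-point maps $\sO(\fX_\eta)$ into $A_\lambda$ and the coordinates of $\fX$ into $E_\lambda$.
\end{itemize}
These triples form a directed set.

By Proposition \ref{towers} and Corollary \ref{unram}, for each $\lambda$ there is a chart $\fX_\lambda$ over $\sM(A_\lambda)$ with two properties. The elements of $E_\lambda$ are monomials times units on it. The inclusion $A_\lambda\to K$ lifts to a point of $\fX^*_{\lambda,\eta}$ at which $\fX_{\lambda,\eta}\to X$ is unramified.

For each tower $\fY\to\fX$ in $\mathcal T_\lambda$, the composite $\sO(\fX_\eta)\to A_\lambda\to\sO(\fX_{\lambda,\eta})$ defines a monomial morphism $\fX_\lambda\to\fX$. Corollary \ref{basechange} then gives finitely many towers over $\fX_\lambda$, on which $\sF$ is monomial. As $\fX_\lambda$ does not satisfy $(*)$, there is a point
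\[y_\lambda\in Y\times_X\fX^*_{\lambda,\eta}\]
which the towers obtained from $\mathcal T_\lambda$ do not uniformize.

\subsubsection{Passage to the limit}
Choose an ultrafilter containing all the sets $\{\lambda\geq\lambda_0\}$. Let $H_\lambda$ be the completed algebraic closure of $\sH(y_\lambda)$, and let $\Omega$ be the ultraproduct of the $H_\lambda$.

An element $c\in K\bd$ lies in $A_\lambda$ for almost all $\lambda$; let $\sigma(c)$ be the class of $(c(y_\lambda))_\lambda$. If $0\neq c\in K^\circ$, then $c\in E_\lambda$ for almost all $\lambda$, so $0\neq\sigma(c)\in\Omega^\circ$. Thus $\sigma$ defines a morphism of an-fields $K\to\Omega$, which need not be local.

There is $\alpha$ such that almost all $y_\lambda$ lie above $V_\alpha$. They define a point $\theta\colon B_\alpha\to\Omega$ with $\theta|_A=\sigma\circ\xi$ and $|\theta(T_l)|<1$ for all $l$. By Corollary \ref{goingup}, $\sigma$ extends to an an-field $L=\cl(K,t_1,\dots,t_N)$ in such a way that $\sigma(t_l)=\theta(T_l)$.

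We have $t_l\in L^\circ$, for otherwise $1/t_l\in L^\circ$ and $|\theta(T_l)|\geq1$. So $\xi$ and the $t_l$ define an $L$-point of $A\{T\}$. It kills $J_\alpha$, because $\sigma$ is injective. We obtain a point $\zeta\colon B_\alpha\to L$ above $\xi$, with $\sigma\circ\zeta=\theta$ and $L=\cl(\zeta(B_\alpha))$.

\subsubsection{The contradiction}
Apply \ref{onepoint} to $\zeta$. This gives a pointed tower $\fY\to\fX$, which belongs to $\mathcal T_\lambda$ for almost all $\lambda$, and an admissible $L$-point $\zeta'$ of $\fY_\eta$. By \ref{ultra}, $\sigma\circ\zeta'$ comes from admissible $H_\lambda$-points $y'_\lambda$.

For almost all $\lambda$, the points $y'_\lambda$ and $y_\lambda$ induce the same $H_\lambda$-point of $Y$, since $\sigma\circ\zeta=\theta$. They also induce the same $H_\lambda$-point of $\fX_\eta$, by the definition of $\sigma$. So $y_\lambda$ lifts along
\[\fY^*_\eta\times_{\fX_\eta}\fX^*_{\lambda,\eta}\to Y\times_X\fX_{\lambda,\eta}.\]
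This morphism is unramified at the lift, because $\fY_\eta\to Y$ is unramified at $y'_\lambda$. By Corollary \ref{basechange}, one of the towers obtained from $\mathcal T_\lambda$ then uniformizes $y_\lambda$. This contradicts the choice of $y_\lambda$.
\end{proof}

\section{Applications}\label{s-appl}

Let $f\colon Y\to X$ be a morphism between compact analytic spaces and let $\sF$ be a coherent sheaf on $Y$. Fix squares as in Theorem \ref{main}, and write $f_i$ for $\fY_{i,\eta}\to\fX_{i,\eta}$.

\begin{coro}[Algebraization and flattening]
Each $\fY_i\to\fX_i$ is the completion of a morphism between schemes of finite presentation over $k'^\circ$. Both it and $f_i$ are flat with geometrically reduced fibres. The quotient of $h_i^*\sF$ by its sections supported above $\fX_{i,\eta}\setminus\fX^*_{i,\eta}$ is flat over $\fX_{i,\eta}$.
\end{coro}

\begin{proof}
The defining equations are polynomial, and an étale algebra over $P/\pi P$ lifts to an étale algebra over $P$ for any $k^\circ$-algebra $P$. This gives the first assertion, and the second is read off the equations.

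For the third, consider a summand $\sO/(\mu)$. Write $\mu=\mu'\mu''$, where $\mu''$ collects the variables that occur in no equation of $\fY_i$ over $\fX_i$. Then $\mu'$ is invertible above $\fX^*_{i,\eta}$. The sheaf $\sO/(\mu'')$ is flat over $\fX_{i,\eta}$, so it has no section supported above the complementary divisor. Hence it is the quotient in question.
\end{proof}

The next statement complements the description of images in \cite[Thm.~7.9]{Duc21}.

\begin{coro}[Images]
There is a finite family of morphisms from generic fibres of charts to $X$ which uniformizes $f(Y)$, and the union of whose images is exactly $f(Y)$.
\end{coro}

\begin{proof}
By flatness, the image of $\fY_i$ is a quasi-compact open formal subscheme of $\fX_i$, whose generic fibre is the image of $f_i$. Cover it by finitely many connected affine open subsets.
\end{proof}

\begin{coro}[All fibres at once]
Let $x\in X$. Consider the points $x'\in\fX^*_{i,\eta}$ above $x$ at which $g_i$ is unramified. They are finite in number, and each $\sH(x')$ is finite over $\sH(x)$. The connected components of the formal schemes $\fY_i\times_{\fX_i}\Spf\sH(x')^\circ$ are charts over $\sH(x)$, and they uniformize $Y_x$.
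\end{coro}

\begin{proof}
These points are isolated rigid points of the compact fibres of the $g_i$. The coordinates of $\fX_i$ take non-zero values at them, so the equations of a semistable morphism specialize to those of a chart. The last assertion follows from Theorem \ref{main}(1).
\end{proof}

\section{Failure in positive characteristic}\label{s-charp}

\subsection{}
In this section $k$ has characteristic $p>0$. Choose elements $c_j\in k^\circ$, for $j\geq1$, which tend to $0$ and are non-zero exactly when $j$ is a power of $2$. Put $a(T)=\sum_jc_jT^{p^j}$; this series may be taken entire. Let $X=\sM(k\{b,x\})$, and let $Y$ be the hypersurface
\[z^p-b^{p-1}z=b^{p-1}\big(xt+a(t)\big)\]
in $\sM(k\{b,x,t,z\})$. It is a flat family of curves over $X$, quasi-smooth where $b\neq0$.

\begin{theo}\label{counter}
There is no finite family of morphisms $Y_i\to X_i$ between compact analytic spaces, compatibly mapped to $Y\to X$, such that:
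\begin{enumerate}
\item $\dim X_i\leq2$ for all $i$;
\item each $Y_i\to X_i$ is flat, with geometrically reduced fibres of dimension $\leq1$;
\item the images of the $Y_i$ cover $Y$.
\end{enumerate}
\end{theo}

The proof approaches the origin of $X$ along truncations of a generalized power series, modelled on Abhyankar's solution $\sum_{j\geq1}b^{-1/p^j}$ of $w^p-w=1/b$.

\begin{proof}
Suppose that such a family exists. We may assume that $k$ is algebraically closed and that all the spaces are affinoid. Put $\gamma_j=c_j^{1/p^j}$.

\subsubsection{A sequence of points}
For $N\geq1$, give $k(b,e,t)$ the Gauss norm with $|b|=|\pi|^N$ and $|e|=|t|=1$. In its completed algebraic closure put
\[x=b^2e-\sum_{j=1}^N\gamma_j\,b^{1-1/p^j},\]
and choose a root $z$ of the equation of $Y$. This defines a point $y_N\in Y$. If $\xi_N$ is its image in $X$, the residue field of $\sH(\xi_N)$ has transcendence degree $2$ over that of $k$, and the class of $t$ is transcendental over it.

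Infinitely many $y_N$ lift to points $y'_N$ of one member $Y'=\sM(B')\to X'=\sM(A')$ of the family. Let $\xi'_N\in X'$ be their images. By (1), the residue field of $\sH(\xi'_N)$ is algebraic over that of $\sH(\xi_N)$. Hence
\[\Big|\sum_lP_lt^l\Big|(y'_N)=\max_l|P_l(\xi'_N)|\]
for every finite family $(P_l)$ in $A'$.

Fix a non-principal ultrafilter on these $N$. Let $y'$ be the limit of the $y'_N$, and let $\xi'$ be its image. The equality above holds at $y'$, so $t(y')$ is transcendental over $\sH(\xi')$. Thus $y'$ is a non-rigid point of the geometrically reduced curve $Y'_{\xi'}$, and $Y'\to X'$ is quasi-smooth of relative dimension one at $y'$. After replacing $Y'$ by an affinoid neighbourhood of $y'$, there is a quasi-étale $X'$-morphism $u\colon Y'\to\mathbf A^1_{X'}$.

\subsubsection{Taylor expansions}
Let $\tau\colon B'\to B'[\![U]\!]$ be the Taylor homomorphism over $A'$, with $\tau(u)=u+U$. Put $\varphi=\tau(t)-t$ and $\psi=\tau(z)-z$. These series have no constant term.

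Some coefficient of $\varphi$ is non-zero at $y'$. Otherwise all of them vanish on the irreducible component $C$ of $Y'_{\xi'}$ through $y'$. Choose a rigid point of $C$, and let $P$ be the minimal polynomial over $\sH(\xi')$ of the value of $t$ there. Then $P(t)$ has zero Taylor expansion at that point, so it vanishes on $C$. This contradicts the transcendence of $t(y')$.

Since $a$ is additive, $\psi^p-b^{p-1}\psi=b^{p-1}(x\varphi+a(\varphi))$. Define $w_j\in k[x,1/b]$ by
\[w_0=-x/b,\qquad w_j=w_{j-1}^p-c_j/b.\]
The series $W=\sum_{j\geq0}w_jT^{p^j}$ satisfies $W^p-W=(xT+a(T))/b$. So $\psi/b-W(\varphi)$ equals its own $p$-th power, and it has no constant term. Therefore
\begin{equation}\label{eq-psi}
\psi=\sum_{j\geq0}bw_j\,\varphi^{p^j}\qquad\text{in }B'[1/b][\![U]\!].
\end{equation}

\subsubsection{A valuation}
For $g\in B'$, let $\nu(g)\in[0,\infty]$ be the limit of $\log|g(y'_N)|/\log|\pi|^N$ along the ultrafilter. This is a semivaluation with $\nu(b)=1$, and $\nu(g)=0$ whenever $g(y')\neq0$. Let $V$ be the complete valuation ring of rank one associated with $\nu$. Let $\Lambda$ be the completed local ring of $B'$ at the prime $\{\nu>0\}$.

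This prime is finitely generated, so $\nu$ has a positive lower bound on it, and $B'\to V$ extends to $\Lambda$. The ideal $\{\nu\geq1\}$ of $\Lambda$ contains a power of the maximal ideal, and so has finite colength. Consequently \emph{$\nu$ takes only finitely many values less than $1$ on $\Lambda$.}

On the other hand, induction on $j$ shows that at $y_N$, for $j\leq N$,
\[w_j=\Big(\sum_{j<i\leq N}\gamma_i\,b^{-1/p^i}-be\Big)^{p^j}.\]
Let $j^+$ be the least power of $2$ greater than $j$. For fixed $j$ and large $N$, the term $i=j^+$ dominates. Hence
\[\nu(bw_j)=1-p^{\,j-j^+}.\]
These numbers lie in $(0,1)$, and there are infinitely many of them, because $j^+-j$ is unbounded.

\subsubsection{End of the proof}
Let $d$ be the least index at which the coefficient of $\varphi$ is a unit of $\Lambda$. Weierstrass division by $\varphi(U)-T$ shows that $\Lambda[\![U]\!]$ is free over $\Lambda[\![T]\!]$, via $T\mapsto\varphi$, with basis $1,U,\dots,U^{d-1}$. The same holds with $V$ in place of $\Lambda$.

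Write $\psi=\sum_{l<d}\psi_l(\varphi)U^l$ with $\psi_l\in\Lambda[\![T]\!]$. All the $bw_j$ lie in $V$. Comparing with \eqref{eq-psi} in $V[\![U]\!]$, we find that $\psi_0$ maps to $\sum_jbw_jT^{p^j}$. So every $bw_j$ lies in the image of $\Lambda$, and $\nu$ takes infinitely many values less than $1$ on $\Lambda$. This is a contradiction.
\end{proof}

\end{document}
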